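\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\hat}{\widehat}
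\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Fundamental groups of noncollapsed Ricci limits]{Local finiteness and stability of fundamental groups\\ in noncollapsed spaces\\ with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fundamental group near the singularities of a noncollapsed Ricci limit space $X^n$. Under a two-sided Ricci bound, we prove that the local fundamental group of the regular set at any point $x$ is finite. Its order is at most $1/\theta(x)$, where $\theta$ is the volume density, and this is sharp. This is the Riemannian counterpart of Koll\'ar's conjecture on log terminal singularities, and it strengthens the vanishing of the local first Betti number proved by Sun, Wang and Zhang.

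Under a lower Ricci bound alone, we prove that the fundamental group can be lost in the limit only along a set of codimension four. In particular, it is stable whenever the limit is a compact Lipschitz manifold.

The proofs carry two tools of Bru\`e, Pigati and Semola over to covering spaces. They yield:
\begin{itemize}
\item[(i)] a sharp gradient estimate for the Green-type distance on coverings, possibly infinite, of the complement of a codimension three set;
\item[(ii)] a codimension four bound for the fixed points of limits of free actions, obtained from the topology of good level sets.
\end{itemize}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M_i^n,g_i,p_i)$ be complete Riemannian manifolds of dimension $n\ge3$ with
\begin{equation}\label{eq:class}
\Ric_{g_i}\ge-(n-1)\,,\qquad \vol(B_1(p_i))\ge v>0\,.
\end{equation}
A pointed Gromov--Hausdorff limit $(X,\dist,p)$ of such a sequence is called a \emph{noncollapsed Ricci limit space}. By the work of Cheeger and Colding \cite{CC96,CC97}, its tangent cones are metric cones, and the density
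\[
\theta(x):=\lim_{r\to0}\frac{\haus^n(B_r(x))}{\omega_nr^n}\in(0,1]
\]
exists at every point. The set $\Reg:=\{\theta=1\}$ of regular points has full measure. If the Ricci curvature is also bounded above, then $\Reg$ is an open manifold, and Cheeger and Naber \cite{CN15} proved that its complement has Minkowski codimension at least four.

The space $X$ is semi-locally simply connected \cite{PanWei}. This says nothing about loops that wind around the singular set, as they do in $\R^4/\Gamma$. Such loops carry the holonomy of flat bundles over $\Reg$, and they account for the part of $\pi_1(M_i)$ that disappears in the limit.

For log terminal singularities in algebraic geometry, Koll\'ar conjectured that the local fundamental group is finite. Braun \cite{Braun} proved this, including the version for the smooth locus. In the Riemannian setting, Sun, Wang and Zhang \cite{SWZ} showed that the local first Betti number of $\Reg$ vanishes under a two-sided Ricci bound. Their theorem leaves open whether the local fundamental group of $\Reg$ is finite. One difficulty is that the singular set is not known to be topologically tame, so the group is not even known to be finitely generated.

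\subsection{Finiteness of local fundamental groups}

Our first theorem settles this problem, with the optimal bound.

\begin{theorem}[Local fundamental group of the regular set]\label{thm:bounded}
Let $X^n$ be a noncollapsed Ricci limit of manifolds with $|\Ric_{g_i}|\le n-1$. For every $x\in X$ and $R>0$ there is $r\in(0,R)$ such that the image of
\[
\pi_1(B_r(x)\cap\Reg)\to\pi_1(B_R(x)\cap\Reg)
\]
has at most $1/\theta(x)$ elements. If $X$ is a metric cone with vertex $o$, then $|\pi_1(\Reg)|\le1/\theta(o)$.
\end{theorem}

\begin{remark}[Kronheimer's spaces]
Equality holds for $\R^{n-4}\times\R^4/\Gamma$ with $\Gamma<\mathrm{SU}(2)$ finite. These cones are limits of Ricci flat manifolds by \cite{Kronheimer}.
\end{remark}

The upper Ricci bound enters only through the size of the singular set. We will work in the larger class of noncollapsed $\RCD$ spaces \cite{DPG}, that is, $\RCD(K,n)$ spaces whose measure is $\haus^n$.

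\begin{definition}
A closed subset $S$ of a noncollapsed $\RCD(K,n)$ space is \emph{thin} if, for every bounded set $B$ and every $k<3$, we have $\haus^n(B\cap B_r(S))=O(r^k)$ as $r\to0$.
\end{definition}

Thus thin sets are those of Minkowski codimension at least three. They do not disconnect balls (Lemma~\ref{lem:convex}), so we omit base points.

\begin{theorem}\label{thm:thin}
Let $(X,\dist,\haus^n)$ be an $\RCD(-(n-1),n)$ space, let $S\subset X$ be thin, and let $x\in X$.
\begin{itemize}
\item[(i)] If $\haus^n(B_1(x))\ge v$, then the image of $\pi_1(B_\delta(x)\setminus S)\to\pi_1(B_1(x)\setminus S)$ has at most $N$ elements. Here $\delta>0$ and $N$ depend only on $n$ and $v$.
\item[(ii)] For every $R>0$ there is $r\in(0,R)$ such that the image of $\pi_1(B_r(x)\setminus S)\to\pi_1(B_R(x)\setminus S)$ has at most $1/\theta(x)$ elements.
\end{itemize}
In particular, the local fundamental group $\pi_1^{\loc}(X\setminus S,x):=\varprojlim_r\pi_1(B_r(x)\setminus S)$ has order at most $1/\theta(x)$.
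\end{theorem}

The constants in (i) do not depend on $S$. The example $\R^n\setminus\R^{n-2}$ shows that codimension three cannot be lowered to two. As a consequence, the theorem of Myers and the finiteness theorem of Anderson \cite{AndersonShort} survive the removal of a thin set.

\begin{corollary}\label{cor:global}
Let $S$ be a thin subset of a noncollapsed $\RCD(K,n)$ space $X$.
\begin{itemize}
\item[(i)] If $K=n-1$, then $|\pi_1(X\setminus S)|\le\haus^n(S^n)/\haus^n(X)$.
\item[(ii)] If $K=-(n-1)$, $\diam X\le D$ and $\haus^n(X)\ge v$, then $\pi_1(X\setminus S)$ is finitely presented. It belongs to a finite list of groups depending only on $n$, $v$ and $D$.
\end{itemize}
\end{corollary}

Both statements apply to $\pi_1(\Reg)$ for compact noncollapsed limits of Einstein manifolds, with the corresponding bounds on the Einstein constant.

\subsection{A codimension four theorem for the fundamental group}

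In this subsection $n\ge4$, and we assume only a lower Ricci bound. Singularities of codimension two do occur now. We show that they cannot absorb any fundamental group, and that the same is true in codimension three.

For $x$ in a manifold $M$, let $\sys(x)\in(0,\infty]$ be the length of the shortest loop at $x$ that is not contractible in $M$. Symmetric balls are defined in Section~\ref{sec:notation}.

\begin{theorem}[$\eps$-regularity for loops]\label{thm:eps}
There is $\eps=\eps(n,v)>0$ with the following property. Let $M^n$ be complete, with $\Ric\ge-(n-1)$ and $\vol(B_1(x))\ge v$. If $B_r(x)$ is $(n-3,\eps)$-symmetric for some $r\le1$, then $\sys(x)>\eps r$.
\end{theorem}

\begin{corollary}\label{cor:sys}
Let $M^n$ be complete.
\begin{itemize}
\item[(i)] If $\Ric\ge-(n-1)$ and $\vol(B_1(p))\ge v$, then for all $r>0$
\[
\vol\big(\{x\in B_1(p)\,:\,\sys(x)\le r\}\big)\le C(n,v)\,r^4\,.
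\]
\item[(ii)] If $\Ric\ge0$, the volume growth is Euclidean, and some blow-down splits off $\R^{n-3}$, then $M$ is simply connected.
\end{itemize}
\end{corollary}

\begin{remark}[A quotient of the Eguchi--Hanson metric]
The Eguchi--Hanson space has a free isometric involution, and the quotient is asymptotic to $\R^4/\Z_4$. Rescaled products of this quotient with $\R^{n-4}$ show that the exponent $4$ and the number $n-3$ above are optimal.
\end{remark}

For a converging sequence, we obtain a picture much like that of an orbifold covering.

\begin{theorem}[Limits of universal covers]\label{thm:covers}
Let $M_i^n$ be closed manifolds with $\Ric\ge-(n-1)$, $\vol(M_i)\ge v$ and $\diam M_i\le D$, converging to $X$. There is a closed set $S\subset X$ with
\[
\haus^n(B_r(S))\le C(n,v,D)\,r^4\qquad\text{for all }r>0
\]
such that the following hold.
\begin{itemize}
\item[(i)] Every subsequence has a further subsequence along which $\pi_1(M_i)$ is isomorphic to a fixed group $\Gamma$, and the universal covers converge to a space $Y$ with a proper isometric action of $\Gamma$ such that $Y/\Gamma=X$.
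\item[(ii)] This action is free over $X\setminus S$. The stabilizer of a point over $x\in S$ is a quotient of the finite group $\pi_1^{\loc}(X\setminus S,x)$.
\item[(iii)] For all large $i$, the group $\pi_1(M_i)$ is a quotient of $\pi_1(X\setminus S)$.
\end{itemize}
\end{theorem}

\begin{corollary}[Stability]\label{cor:stable}
In the setting of Theorem~\ref{thm:covers}, suppose that each point of $X$ has either a tangent cone splitting off $\R^{n-3}$, or a neighbourhood bi-Lipschitz to an open subset of $\R^n$. Then $\pi_1(M_i)\cong\pi_1(X)$ for all large $i$.
\end{corollary}

Some assumption on $X$ is needed, by the examples in \cite{AndersonShort,Otsu}.

\subsection{Strategy of proof}

Our starting point is the paper of Bru\`e, Pigati and Semola \cite{BPS}. They replace distance spheres by level sets of a distance built from the Green function. They also show that the good level sets provided by the slicing theorem of \cite{CN15} are uniformly locally contractible surfaces. In \cite[Section 9.2]{BPS} they lift these objects to a finite covering, in order to prove that certain three-dimensional balls are simply connected. We develop this idea in two directions.

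For Theorem~\ref{thm:thin}, we work on the universal cover of $B_1(x)\setminus S$. It is incomplete and may have infinitely many sheets. Its geodesics may run into $S$, so volume comparison is not available. We use instead the Green-type distance $b$ of the covering. A subharmonic function upstairs descends to the base if we take its supremum over each fibre, and on the base a thin set is a removable singularity. Applying this twice, we find that Colding's estimate $|\nabla b|\le1$ holds on the covering, up to lower order terms.

It follows that each nearby point of a fibre contributes at least the Euclidean amount to the Green function of the base. The latter is asymptotic to $1/\theta(x)$ times the Euclidean Green function. This bounds the number of deck transformations with small displacement.

For Theorem~\ref{thm:eps}, a blow-up reduces the problem to free actions of $\Z_p$ whose limits fix a set of codimension at most three. In codimension two, we choose a good level set in the quotient that passes close to the fixed set. Its preimage is again a good level set. Local connectedness upstairs and local simple connectedness downstairs then force the action to have a fixed point. In codimension three, the quotient would converge to a cone over a nontrivially covered surface, which \cite{BPS} rules out.

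\subsection{Related literature}

The bound of $|\pi_1|$ by the reciprocal of the asymptotic volume ratio goes back to Li \cite{Li} and Anderson \cite{AndersonTop}, and we use Anderson's way of counting short loops. The case $S=\emptyset$ of Theorem~\ref{thm:thin} is contained in the results of \cite{PanWei,Wang}.

Limits of polarized K\"ahler--Einstein manifolds are log terminal varieties \cite{DS}. For them, finiteness follows from \cite{Braun}, and a bound in terms of the normalized volume is due to Xu and Zhuang \cite{XZ}. Our proof uses no complex structure.

The gradient estimate for the Green-type distance is due to Colding \cite{Colding}, and Honda and Peng \cite{HP} extended it to $\RCD(0,N)$ spaces. Removing a singular set of high codimension from a Bochner inequality is a familiar device; see for instance \cite{Bamler,ChenWang,Honda}. The ramified orientation double cover is studied in \cite{BBP}. What is new here is the treatment of infinite coverings, about which nothing is known beforehand.

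Theorem~\ref{thm:eps} and Corollary~\ref{cor:sys}~(ii) extend to all dimensions the three-dimensional results of Zhu \cite{Zhu}. Isotropy groups of limit actions in dimensions four and five play a role in the work of Huang and Huang \cite{HH} and of Huang \cite{Huang}. For a recent discussion of the stability problem in dimension four, see \cite{BB}.

\subsection{Open questions}

We do not know what happens between codimensions two and three.

\begin{question}
Does Theorem~\ref{thm:thin} hold for every closed set $S$ with $\haus^{n-2}(S)=0$?
\end{question}

\begin{question}
Does Corollary~\ref{cor:stable} hold whenever $X$ is a topological manifold?
\end{question}

\section{Notation and terminology}\label{sec:notation}

\begin{tabular}{p{2cm}p{11cm}}
$B_r(A)$ & Open $r$-neighbourhood of a point or set $A$\\
$C(Z)$ & Metric cone over $Z$\\
$c_n$ & The constant $1/(n(n-2)\omega_n)$, so that $c_n|z|^{2-n}$ is the Green function of $\R^n$\\
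$\Gamma(s)$ & Elements of a group of isometries $\Gamma$ that move a given base point by less than $s$
\end{tabular}

\medskip

A ball $B_r(x)$ is \emph{$(k,\eps)$-symmetric} if its pointed Gromov--Hausdorff distance from the $r$-ball at a vertex of some cone $\R^k\times C(Z)$ is less than $\eps r$. We write $\Sing^k_{\eps,r}$ for the set of points $x$ such that no ball $B_s(x)$ with $r\le s<1$ is $(k+1,\eps)$-symmetric. We set $\Sing^k_\eps:=\bigcap_{r>0}\Sing^k_{\eps,r}$. These sets are closed.

Integrals are taken with respect to $\haus^n$. Differential inequalities are understood weakly, for functions in $W^{1,2}_{\loc}$.

\section{Preliminaries}

In this section $X$ is a noncollapsed $\RCD(-\kappa,n)$ space with $\kappa\ge0$.

\subsection{Harmonic functions}

Nonnegative solutions of $\Delta f\ge-\kappa f$ satisfy the Caccioppoli inequality. They also satisfy Moser's local bound of $\sup f$ by any $L^p$ average; see \cite{BjornBjorn}. The maximum of two such subsolutions is a subsolution. Hence, by the Caccioppoli inequality,
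\begin{equation}\label{eq:sup}
\begin{gathered}
\text{a countable supremum of nonnegative subsolutions is a subsolution,}\\
\text{provided that it lies in }L^2_{\loc}\,.
\end{gathered}
\end{equation}

Let $h$ be harmonic on an open set. It is locally Lipschitz, with the usual interior gradient estimate \cite{Jiang}. By the refined Kato inequality \cite[Theorem 3.4]{GV}, we have $|\nabla h|^q\in W^{1,2}_{\loc}$ and
\begin{equation}\label{eq:kato}
\Delta|\nabla h|^q\ge-q\kappa|\nabla h|^q\qquad\text{for every }q>\frac{n-2}{n-1}\,.
\end{equation}
We will also use the local Bochner inequality \cite{ZZ}. If $f\in W^{1,2}_{\loc}$ and $\Delta f\in W^{1,2}_{\loc}\cap L^\infty_{\loc}$, then
\begin{equation}\label{eq:bochner}
\tfrac12\Delta|\nabla f|^2\ge\tfrac1n(\Delta f)^2+\langle\nabla f,\nabla\Delta f\rangle-\kappa|\nabla f|^2\,.
\end{equation}

The next lemma is the computation of \cite{Colding}, with a correction for negative curvature. Put
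\[
\Phi(t):=\int_t^1s^{3-n}\,ds\,,\qquad\text{so that}\qquad 0\le\Phi(t)\le t^{3-n}\quad\text{for }0<t\le1\,.
\]

\begin{lemma}\label{lem:colding}
Let $h>0$ be harmonic on an open set, and let $b:=h^{1/(2-n)}$. Then $h|\nabla b|^2-\kappa\Phi(b)$ is subharmonic.
\end{lemma}

\begin{proof}
Let $w:=|\nabla b|^2\in W^{1,2}_{\loc}\cap L^\infty_{\loc}$. The chain rule gives $\Delta b=(n-1)w/b$ and $\Delta b^2=2nw$. We apply \eqref{eq:bochner} to $f=b^2$, for which $|\nabla f|^2=4b^2w$, and obtain
\[
4nw^2+8b\langle\nabla b,\nabla w\rangle+2b^2\Delta w\ge4nw^2+4nb\langle\nabla b,\nabla w\rangle-4\kappa b^2w\,.
\]
Since $\nabla h=(2-n)h\nabla b/b$, this says that $\Delta(hw)\ge-2\kappa hw$. On the other hand,
\[
\Delta\Phi(b)=-b^{3-n}\Delta b+(n-3)b^{2-n}w=-2hw\,.\qedhere
\]
\end{proof}

\subsection{Green functions}

Assume that
\begin{equation}\label{eq:setting}
\kappa=n-1\,,\qquad\haus^n(B_1(x))\ge v\,,\qquad X\ne B_4(x)\,.
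\end{equation}
The Dirichlet Green function $G$ of $B_1(x)$ is symmetric and continuous off the diagonal. The heat kernel bounds of \cite{JLZ} and the Poincar\'e inequality give
\begin{equation}\label{eq:Gupper}
0\le G(y,z)\le C_0\,\dist(y,z)^{2-n}\,,\qquad C_0=C_0(n,v)\,.
\end{equation}
We need its behaviour at the pole. The following is a variant of statements in \cite[Section 4]{BPS} and \cite{HP}.

\begin{lemma}\label{lem:pole}
Let $y\in B_1(x)$, and let $g$ be a function such that $g-G(y,\cdot)$ is harmonic near $y$. Then
\[
\lim_{z\to y}\dist(y,z)^{n-2}g(z)=\frac{c_n}{\theta(y)}\,.
\]
If $\theta(y)=1$, then $b:=(g/c_n)^{1/(2-n)}$ satisfies $\lim_{r\to0}\|\nabla b\|_{L^\infty(B_r(y))}\le1$.
\end{lemma}

\begin{proof}
Let $H_t$ be the heat kernel of $X$. The function $g-\int_0^1H_t(y,\cdot)\,dt$ has bounded Laplacian near $y$, so it is bounded there.

Take any sequence $r_j\to0$ such that $(X,\dist/r_j,y)$ converges to a cone with vertex $o$. The heat kernel of the cone with pole $o$ is $\theta(y)^{-1}(4\pi t)^{-n/2}e^{-\dist_o^2/4t}$. By the convergence of heat kernels \cite{AHT} and the Gaussian upper bound,
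\[
h_j:=r_j^{n-2}g/c_n\to\theta(y)^{-1}\dist_o^{2-n}
\]
locally uniformly away from $o$. This proves the first claim.

Suppose now that $\theta(y)=1$, and work in the rescaled spaces. The functions $h_j$ are harmonic, so the convergence is strong in $W^{1,2}_{\loc}$ \cite{AH}. Hence $b_j:=h_j^{1/(2-n)}$ satisfies $|\nabla b_j|\to1$ in $L^2$ on the annulus $\{1/2<\dist_y<4\}$. By Lemma~\ref{lem:colding}, the functions
\[
\big[h_j(|\nabla b_j|^2-1)-\kappa r_j^2\Phi(b_j)\big]^+
\]
are subharmonic. They tend to zero in $L^1$ on this annulus, and therefore in $L^\infty$ on $\{1\le\dist_y\le2\}$. Since $|\nabla b_j|$ is the rescaling of $|\nabla b|$, the second claim follows.
\end{proof}

\subsection{Thin sets and coverings}

\begin{lemma}\label{lem:convex}
Let $S\subset X$ be closed, with $\haus^{n-1}(S)=0$. Any two points $z,z'\in X\setminus S$ are joined in $X\setminus S$ by paths of length arbitrarily close to $\dist(z,z')$. In particular, $S$ does not disconnect any connected open set.
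\end{lemma}

Indeed, almost every point is joined to $z$ by a minimizing geodesic avoiding $S$; see \cite[Section 3]{CC00} and \cite[Appendix A]{KM}. The lemma applies to thin sets, whose Hausdorff dimension is at most $n-3$.

Connected open subsets of $X$ have simply connected universal covers, by \cite{Wang}. Their deck groups are countable. We give a covering the lifted length distance and the lifted measure, so that it is locally isomorphic to $X$.

We will use the following theorem of Macbeath; see \cite[Theorem I.8.10]{BH}.

\begin{lemma}\label{lem:presentation}
Let $\Gamma$ act isometrically on a simply connected length space. Suppose that every point is at distance less than $L$ from the orbit of the base point. Then $\Gamma$ has a presentation whose generators are the elements of $\Gamma(2L)$, and whose relations are the identities $ab=c$ that hold among them.
\end{lemma}

\section{The Green-type distance on a covering}

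Throughout this section we assume \eqref{eq:setting}, and we fix a thin set $S$. Let
\[
\pi:\hat U\to U:=B_1(x)\setminus S
\]
be the universal cover, with deck group $\Gamma$ and length distance $\hat\dist$. Our goal is the following Euclidean lower bound for its Green function.

\begin{proposition}\label{prop:green}
Let $\hat y\in\hat U$ be such that $y:=\pi(\hat y)$ lies in $B_{1/8}(x)$ and $\theta(y)=1$. There is a function $\hat G\ge0$ on $\hat U\setminus\{\hat y\}$ with the following properties.
\begin{itemize}
\item[(i)] If $\pi(\hat z)\ne y$, then $\sum_{\gamma\in\Gamma}\hat G(\gamma\hat z)\le G(y,\pi(\hat z))$.
\item[(ii)] If $0<\hat\dist(\hat y,\hat z)<\ell\le1/4$, then $\hat G(\hat z)\ge c_n(1-C_1\ell)\,\ell^{2-n}$, where $C_1=C_1(n,v)$.
\end{itemize}
\end{proposition}

\subsection{Removing a thin set}

\begin{lemma}\label{lem:remove}
Let $O\subset X$ be open and let $2<k<3$. Let $0\le f\in L^2_{\loc}(O)\cap W^{1,2}_{\loc}(O\setminus S)$ satisfy $\Delta f\ge-\lambda f$ on $O\setminus S$, where $\lambda\ge0$. Assume that, for every compact $K\subset O$,
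\begin{equation}\label{eq:growth}
\|f\|_{L^2(K\cap B_r(S))}=o(r^{2-k/2})\qquad\text{as }r\to0\,.
\end{equation}
Then $f\in W^{1,2}_{\loc}(O)$ and $\Delta f\ge-\lambda f$ on $O$. Condition \eqref{eq:growth} holds whenever $f\in L^\infty_{\loc}(O)$.
\end{lemma}

\begin{proof}
The last claim holds because $r^{k/2}=o(r^{2-k/2})$.

Let $0\le\chi\le1$ be Lipschitz, with compact support $K\subset O$. Let $K'\subset O$ be a compact neighbourhood of $K$. Choose Lipschitz functions $0\le\eta_r\le1$ that vanish on $B_r(S)$, equal $1$ outside $B_{2r}(S)$, and satisfy $|\nabla\eta_r|\le1/r$. For small $r$, the Caccioppoli inequality with a cut-off supported in $B_{3r}(S)\setminus B_{r/2}(S)$ gives
\[
\|\nabla f\|_{L^2(K\cap B_{2r}(S)\setminus B_r(S))}\le Cr^{-1}\|f\|_{L^2(K'\cap B_{3r}(S))}\,.
\]
Since $S$ is thin, it follows from \eqref{eq:growth} that
\[
E_r:=\int_K|\nabla f||\nabla\eta_r|\le Cr^{-2}\cdot o(r^{2-k/2})\cdot r^{k/2}\to0\,.
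\]

Fix $\tau>0$ and let $\beta(t):=t/(1+\tau t)$. Note that $\beta\le1/\tau$ and $\beta(t)=t\sqrt{\beta'(t)}$. Testing the inequality for $f$ with $\eta_r\chi^2\beta(f)$, we get
\begin{align*}
\int\eta_r\chi^2\beta'(f)|\nabla f|^2&\le\frac{E_r}{\tau}+2\int\eta_r\chi\beta(f)|\nabla f||\nabla\chi|+\lambda\int\chi^2f^2\\
&\le\frac{E_r}{\tau}+\frac12\int\eta_r\chi^2\beta'(f)|\nabla f|^2+\int(2|\nabla\chi|^2+\lambda\chi^2)f^2\,.
\end{align*}
We absorb the middle term, let $r\to0$, and then let $\tau\to0$. This shows that $\chi|\nabla f|\in L^2(O\setminus S)$.

As $k>2$, we have $\int_K|\nabla\eta_r|^2\to0$. So $\eta_r\chi\min\{f,j\}$ converges in $W^{1,2}$ as $r\to0$, and the limits are bounded in $W^{1,2}$ independently of $j$. Hence $\chi f\in W^{1,2}$. Finally, we test with $\eta_r\chi$ and use $E_r\to0$ to obtain the inequality on $O$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:green}}

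There are four steps. In Step 1 we construct $\hat G$ and prove (i). Step 2 gives an energy estimate summed over all sheets. In Step 3 we show that $|\nabla\hat G|$ stays bounded near $S$, and in Step 4 we sharpen this bound and prove (ii). We write $G_y:=G(y,\cdot)$.

\medskip

\emph{Step 1: Construction.} Let $D_j\ni\hat y$ be an increasing sequence of relatively compact open sets exhausting $\hat U$. Let $\hat G_j$ be the Dirichlet Green function of $D_j$ with pole $\hat y$, extended by zero.

For a finite set $F\subset\Gamma$, the function $\sum_{\gamma\in F}\hat G_j\circ\gamma$ has compact support. It has unit poles at distinct points of $\pi^{-1}(y)$ and is subharmonic elsewhere. The function $G_y\circ\pi$ is nonnegative, has a unit pole at every point of $\pi^{-1}(y)$, and is harmonic elsewhere. The maximum principle therefore gives
\begin{equation}\label{eq:domination}
\sum_{\gamma\in\Gamma}\hat G_j\circ\gamma\le G_y\circ\pi\,.
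\end{equation}
So $\hat G_j$ increases to a function $\hat G$ that is harmonic away from $\hat y$ and satisfies (i). Moreover, $\hat G-G_y\circ\pi$ is harmonic near $\hat y$.

We define
\[
h:=1+\hat G/c_n\ge1\,,\qquad b:=h^{1/(2-n)}\le1\,.
\]
The function $b$ is the Green-type distance of the covering. It extends continuously by $b(\hat y)=0$.

\medskip

\emph{Step 2: Energy estimate.} For $z\in U\setminus\{y\}$, set
\[
e(z):=\sum_{\hat z\in\pi^{-1}(z)}|\nabla h|^2(\hat z)\,.
\]
Let $\varphi$ be Lipschitz with compact support in $B_1(x)\setminus\{y\}$. Its support may meet $S$. Since $\hat G_j$ has compact support in $\hat U$, we can test its equation with $(\varphi\circ\pi)^2\hat G_j$. Together with \eqref{eq:domination}, this gives
\[
\int_{\hat U}(\varphi\circ\pi)^2|\nabla\hat G_j|^2\le4\int_{\hat U}(|\nabla\varphi|^2\circ\pi)\,\hat G_j^2\le4\int_U|\nabla\varphi|^2G_y^2\,.
\]
By lower semicontinuity,
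\begin{equation}\label{eq:energy}
\int_U\varphi^2e\le4c_n^{-2}\int_U|\nabla\varphi|^2G_y^2\,.
\end{equation}

We draw two consequences, using \eqref{eq:Gupper}. First, $e\in L^1_{\loc}(B_1(x)\setminus\{y\})$, and
\begin{equation}\label{eq:annulus}
\int_{B_{3/4}(x)\setminus B_{1/4}(x)}e\le C(n,v)\,.
\end{equation}
Second, let $K\subset B_1(x)\setminus\{y\}$ be compact and let $k<3$. Choose $\varphi$ equal to $1$ on $K\cap B_r(S)$, supported in the $r$-neighbourhood of this set, and with $|\nabla\varphi|\le C/r$. Then
\begin{equation}\label{eq:tube}
\int_{K\cap B_r(S)}e=O(r^{k-2})\,.
\end{equation}

\medskip

\emph{Step 3: The gradient is bounded near $S$.} Fix exponents
\[
\frac{n-2}{n-1}<q<1\,,\qquad 2+q<k<3\,,
\]
depending only on $n$. For $z\in U\setminus\{y\}$, let
\[
f(z):=\sup_{\hat z\in\pi^{-1}(z)}|\nabla h|^q(\hat z)\le e(z)^{q/2}\,.
\]
Then $f\in L^2_{\loc}(B_1(x)\setminus\{y\})$. On an evenly covered ball, $f$ is a countable supremum of functions to which \eqref{eq:kato} applies. By \eqref{eq:sup}, it satisfies $\Delta f\ge-\kappa f$ on $U\setminus\{y\}$.

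By H\"older's inequality and \eqref{eq:tube},
\[
\int_{K\cap B_r(S)}f^2\le\Big(\int_{K\cap B_r(S)}e\Big)^q\haus^n(K\cap B_r(S))^{1-q}=O(r^{k-2q})\,.
\]
Since $k-q>2$, condition \eqref{eq:growth} holds. By Lemma~\ref{lem:remove}, $f$ is a subsolution on the whole of $B_1(x)\setminus\{y\}$. Hence it is locally bounded there. Moser's estimate and \eqref{eq:annulus} give, more precisely,
\begin{equation}\label{eq:outer}
f^{2/q}\le C_2(n,v)\qquad\text{on }B_{5/8}(x)\setminus B_{3/8}(x)\,.
\end{equation}

We also need a bound near $y$ on the sheets that do not contain the pole. Let $V\subset U$ be an evenly covered ball centred at $y$. Denote by $\hat G_\gamma$ the functions on $V$ induced by $\hat G$ on the various sheets, with $\hat G_1$ coming from the sheet of $\hat y$. For $\gamma\ne1$, the function $\hat G_\gamma$ is harmonic on $V$, and (i) gives $0\le\hat G_\gamma\le G_y-\hat G_1$. The right-hand side is harmonic on $V$. So the gradient estimate bounds $|\nabla\hat G_\gamma|$ near $y$, uniformly in $\gamma\ne1$.

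\medskip

\emph{Step 4: The sharp estimate.} Fix $\Lambda>1$, and consider
\[
P:=\big[h(|\nabla b|^2-\Lambda)-\kappa\Phi(b)\big]^+\,.
\]
By Lemma~\ref{lem:colding}, $P$ is subharmonic away from $\hat y$. Since $\theta(y)=1$, Lemma~\ref{lem:pole} applied to $g=c_nh$ shows that $P$ vanishes near $\hat y$. Thus $P$ is subharmonic on all of $\hat U$. Moreover, $|\nabla b|\le|\nabla h|/h$, and so $P\le|\nabla h|^2$.

Let $\overline P(z)$ be the supremum of $P$ over $\pi^{-1}(z)$. By Step 3, $\overline P$ is locally bounded on $B_1(x)$, including near $S$ and near $y$. It is subharmonic on $U$ by \eqref{eq:sup}, and hence on $B_1(x)$ by Lemma~\ref{lem:remove}. The maximum principle and \eqref{eq:outer} give $\overline P\le C_2$ on $B_{1/2}(x)$.

We let $\Lambda\downarrow1$ and divide by $h=b^{2-n}$. Almost everywhere on $\pi^{-1}(B_{1/2}(x))$, we find
\[
|\nabla b|^2\le1+\big(C_2+\kappa\Phi(b)\big)b^{n-2}\le1+C_3b\,,\qquad C_3:=C_2+\kappa\,.
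\]
The right-hand side is continuous. By the local Sobolev-to-Lipschitz property, the pointwise Lipschitz constant of $b$ is at most $1+C_3b$ everywhere on this set, away from $\hat y$.

A path of length less than $\ell\le1/4$ starting at $\hat y$ stays in $\pi^{-1}(B_{1/2}(x))$. Integrating along such a path to $\hat z$, we obtain $b(\hat z)\le\ell e^{C_3\ell}$. Therefore
\[
\hat G(\hat z)/c_n=b(\hat z)^{2-n}-1\ge\ell^{2-n}e^{-(n-2)C_3\ell}-1\ge(1-C_1\ell)\,\ell^{2-n}\,,
\]
with $C_1:=(n-2)C_3+1$. This proves (ii). \qed

\section{Proof of Theorem~\ref{thm:thin} and its consequences}

\subsection{Counting short loops}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
It suffices to prove each statement with a smaller outer ball, since enlarging that ball replaces the image by a quotient. By Bishop's inequality, $X\ne B_{4R}(x)$ whenever $R\le R_0(n,v)$. After rescaling, we may thus assume \eqref{eq:setting} and take the outer ball to be $B_1(x)$. We keep the notation of the previous section.

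Let $r<1/10$ and $z\in B_r(x)\setminus S$. Fix a lift $\hat z$, which will be the base point in the definition of $\Gamma(s)$. Let $H_r<\Gamma$ be the image of $\pi_1(B_r(x)\setminus S,z)$.

\medskip

\emph{Claim:} If $N\ge1$ is an integer and $\#\Gamma(5Nr)\le N$, then $|H_r|\le N$.

Lift a loop in $B_r(x)\setminus S$ to a path from $\hat z$ to $\gamma\hat z$. Subdivide the lift at points whose consecutive distances are less than $r$. By Lemma~\ref{lem:convex}, the $j$-th point is at distance less than $2r$ from some $\gamma_j\hat z$. We may take the first $\gamma_j$ to be $1$ and the last to be $\gamma$. Then $\gamma_j^{-1}\gamma_{j+1}\in A:=\Gamma(5r)$, and so $H_r\subset\langle A\rangle$.

The set $A$ is symmetric and contains $1$. Hence the sets $A^j$ increase strictly until they fill $\langle A\rangle$. If $|\langle A\rangle|>N$, then $A^N\subset\Gamma(5Nr)$ has more than $N$ elements. This proves the claim.

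\medskip

Now let $y\in B_{1/8}(x)\setminus S$ be a point other than $z$ with $\theta(y)=1$. Almost every point of $B_{1/8}(x)$ qualifies. By Lemma~\ref{lem:convex}, it has a lift with $\hat\dist(\hat y,\hat z)<\dist(x,y)+r$. For each $\gamma\in\Gamma(s)$ we then have $\hat\dist(\hat y,\gamma\hat z)<\dist(x,y)+r+s$. Proposition~\ref{prop:green} gives
\begin{equation}\label{eq:count}
c_n(1-C_1\ell)\,\ell^{2-n}\cdot\#\Gamma(s)\le G(y,z)\qquad\text{whenever }\dist(x,y)+r+s\le\ell\le\tfrac14\,.
\end{equation}

To prove (i), let $\rho:=\min\{1/16,\,1/(8C_1)\}$ and $r\le\rho/2$. Choose $y$ with $\rho<\dist(x,y)<2\rho$. We use \eqref{eq:count} with $s=\rho$ and $\ell=4\rho$. By \eqref{eq:Gupper},
\begin{equation}\label{eq:uniform}
\#\Gamma(\rho)\le N:=\lceil2\cdot8^{n-2}C_0/c_n\rceil\,.
\end{equation}
The claim gives (i) with $\delta=\rho/(5N)$.

To prove (ii), let $N:=\lfloor1/\theta(x)\rfloor$, so that $1/\theta(x)<N+1$. We apply Lemma~\ref{lem:pole} with pole $x$. It allows us to fix $y\ne x$ so close to $x$ that
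\[
G(x,y)<(N+1)\,c_n\big(1-C_1\dist(x,y)\big)\dist(x,y)^{2-n}\,.
\]
Take $s=5Nr$ and $\ell=\dist(x,y)+r+s$ in \eqref{eq:count}. As $r\to0$, we have $\ell\to\dist(x,y)$ and $G(y,z)\to G(x,y)$. Thus $\#\Gamma(5Nr)\le N$ for small $r$, and the claim gives (ii).

Finally, choose the base points along a path in $X\setminus S$ tending to $x$. By (ii), the images of $\pi_1(B_r(x)\setminus S)$ in $\pi_1(B_R(x)\setminus S)$ stabilize, as $r\to0$, to a group $I_R$ of order at most $1/\theta(x)$. The maps $I_{R'}\to I_R$ for $R'<R$ are onto. Hence $\pi_1^{\loc}(X\setminus S,x)=\varprojlim I_R$ is isomorphic to $I_R$ for all small $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
The limit is a noncollapsed $\RCD(-(n-1),n)$ space, and $X\setminus\Reg$ is thin by \cite{CN15}. So Theorem~\ref{thm:thin}~(ii) applies. If $X$ is a cone, then $\Reg$ is invariant under dilations. The inclusions $B_r(o)\cap\Reg\subset\Reg$ are then homotopy equivalences, which gives the last statement.
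\end{proof}

\subsection{Proof of Corollary~\ref{cor:global}}

(i) The cone $C(X)$ is a noncollapsed $\RCD(0,n+1)$ space \cite{Ketterer,DPG}. Its density at the vertex $o$ is $\haus^n(X)/\haus^n(S^n)$. Let $S'$ be the cone over $S$, including $o$. It is thin, since for $k<3$
\[
\haus^{n+1}(B_R(o)\cap B_r(S'))\le C\int_0^Rt^n\min\{1,r/t\}^k\,dt=O(r^k)\,.
\]
Each set $B_r(o)\setminus S'$ is homeomorphic to $(0,r)\times(X\setminus S)$, and the inclusions between these sets are homotopy equivalences. We conclude by Theorem~\ref{thm:thin}~(ii).

(ii) Let $\Gamma=\pi_1(X\setminus S)$ act on the universal cover of $X\setminus S$. By Lemmas~\ref{lem:convex} and~\ref{lem:presentation}, it is enough to bound $\#\Gamma(4D)$ in terms of $n$, $v$ and $D$. All constants below depend only on these.

We apply \eqref{eq:uniform} with $x=z$ and undo the rescaling. This gives $\rho$ and $N$ such that, at each $z\in X\setminus S$, loops of length less than $\rho$ represent at most $N$ classes. Choose $J$ points of $X\setminus S$, including the base point, such that the open $\rho/8$-balls around them cover $X$. Let $\hat Z$ be the set of all their lifts.

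By Lemma~\ref{lem:convex}, every point of the covering is at distance less than $\rho/8$ from $\hat Z$. A ball of radius $\rho/2$ contains at most $JN$ points of $\hat Z$. A path of length less than $4D$ between two points of $\hat Z$ can be followed by a chain in $\hat Z$ with $m:=\lceil16D/\rho\rceil$ steps, each shorter than $\rho/2$. Hence $\#\Gamma(4D)\le(JN)^m$. \qed

\section{Good level sets and free actions}

The aim of this section is to bound the fixed set of a limit of free actions.

\begin{definition}
Let $p$ be a prime. A \emph{$k$-split fixed point} is a triple
\[
\big(\R^k\times W,\ (0,w),\ \mathrm{id}\times\gamma\big)\qquad\text{with }\gamma w=w
\]
that arises as a pointed equivariant Gromov--Hausdorff limit of triples $(N_i,y_i,\gamma_i)$ of the following kind. The $N_i$ are complete $n$-manifolds with $\Ric\ge-o(1)$ and $\inf_i\vol(B_1(y_i))>0$. Each $\gamma_i$ is an isometry of $N_i$ of order $p$ without fixed points.
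\end{definition}

We allow $\gamma$ to be the identity. Since $p$ is prime, $\overline N_i:=N_i/\langle\gamma_i\rangle$ is a manifold. These quotients are noncollapsed, and they converge to $\R^k\times(W/\langle\gamma\rangle)$; see \cite{FY}. By a diagonal argument, an equivariant tangent cone at a point fixed by $\mathrm{id}\times\gamma$ is again a $k$-split fixed point.

\begin{proposition}\label{prop:fixed}
There is no $k$-split fixed point with $k\ge n-3$.
\end{proposition}

\subsection{Slicing}

We call a harmonic map $u:B_r(q)\to\R^{n-2}$ a \emph{$\delta$-splitting map} if $|\nabla u^a|\le1+\delta$ for each $a$ and
\[
\sum_{a,b}\fint_{B_r(q)}|\langle\nabla u^a,\nabla u^b\rangle-\delta^{ab}|+r^2\sum_a\fint_{B_r(q)}|\Hess u^a|^2\le\delta\,.
\]
Other common conventions amount to a change of $\delta$. We say that $u$ is \emph{$\delta$-good at $q$ up to scale $R$} if, for each $r\le R$, there is an invertible lower triangular matrix $T$ such that $T\circ u$ is a $\delta$-splitting map on $B_r(q)$.

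We need three known results. All manifolds in their statements are complete.

\begin{theorem}[{\cite[Theorem 1.23]{CN15}}]\label{thm:slicing}
For every $\delta>0$ there is $\delta'=\delta'(n,\delta)>0$ with the following property. Let $\Ric\ge-\delta'$, and let $u:B_2(y)\to\R^{n-2}$ be a $\delta'$-splitting map with $u(y)=0$. Then there is a set $E\subset B_1(0)\cap u(B_2(y))$ with $|B_1(0)\setminus E|\le\delta$, such that $u$ is $\delta$-good up to scale $1$ at every point of $B_1(y)\cap u^{-1}(E)$.
\end{theorem}

\begin{theorem}[{\cite[Proposition 7.1]{BPS}}]\label{thm:level}
There are $\delta_0,r_0>0$ and $L>1$, depending only on $n$ and $v$, with the following property. Let $\Ric\ge-(n-1)$ and $\vol(B_1(q))\ge v$. Let $u:B_2(q)\to\R^{n-2}$ be a $\delta_0$-splitting map, and set $\Sigma:=\{u=u(q)\}$. Suppose that $u$ is $\delta_0$-good up to scale $2$ at every point of $\Sigma\cap B_1(q)$. Then, for all $r\le r_0$:
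\begin{itemize}
\item[(i)] any two points of $\Sigma\cap B_r(q)$ are joined by a path in $\Sigma\cap B_{Lr}(q)$;
\item[(ii)] any loop in $\Sigma\cap B_r(q)$ is contractible in $\Sigma\cap B_{Lr}(q)$.
\end{itemize}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.6]{BPS}}]\label{thm:sphere}
If $\R^{n-3}\times C(Z)$ is an $n$-dimensional noncollapsed Ricci limit space, then $Z$ is homeomorphic to $S^2$.
\end{theorem}

\subsection{Proof of Proposition~\ref{prop:fixed}}

Euclidean factors can be absorbed into $W$, so it is enough to treat $k=n-2$ and $k=n-3$.

\medskip

\emph{Step 1: The case $k=n-2$.} Let $\pi_i:N_i\to\overline N_i$ be the projection, and let $\bar y_i:=\pi_i(y_i)$. Choose $v>0$ so that all unit balls centred in $B_1(\bar y_i)$ or $B_1(y_i)$ have volume at least $v$. Let $\delta_0,r_0,L$ be given by Theorem~\ref{thm:level}. Fix $0<\eta<1/2$ with $5L\eta\le r_0$.

The limit of $\overline N_i$ splits off $\R^{n-2}$. So there are $o(1)$-splitting maps $u_i:B_8(\bar y_i)\to\R^{n-2}$ with $u_i(\bar y_i)=0$; see \cite{CC96,CN15}.

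We use Theorem~\ref{thm:slicing} at two scales. On $B_8(\bar y_i)$, it gives sets $E_i\subset B_4(0)$ with $|B_4(0)\setminus E_i|\to0$, such that $u_i$ is $o(1)$-good up to scale $4$ at all points of $B_4(\bar y_i)\cap u_i^{-1}(E_i)$. On $B_{2\eta}(\bar y_i)$, where $u_i$ is still an $o(1)$-splitting map, it shows that $u_i(B_{2\eta}(\bar y_i))$ covers at least half of $B_\eta(0)$ in measure. Hence, for large $i$, there is a point
\[
\bar q_i\in B_{2\eta}(\bar y_i)\qquad\text{with }u_i(\bar q_i)\in E_i\,.
\]
Theorem~\ref{thm:level} then applies at $\bar q_i$ to the level set $\Sigma_i:=\{u_i=u_i(\bar q_i)\}$.

Let $q_i\in B_{2\eta}(y_i)$ be a lift of $\bar q_i$. We claim that Theorem~\ref{thm:level} also applies at $q_i$ to $u_i\circ\pi_i$, whose level set is $\pi_i^{-1}(\Sigma_i)$. Indeed, $\pi_i$ is a local isometry that maps each ball $B_r(z)$ onto $B_r(\pi_i(z))$, at most $p$ to one. Thus, for every function $F\ge0$,
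\[
\fint_{B_r(z)}F\circ\pi_i\le p\fint_{B_r(\pi_i(z))}F\,.
\]
A $\delta$-splitting map therefore lifts to a $p\delta$-splitting map, at every point and every scale. This proves the claim for large $i$.

Since $\dist(y_i,\gamma_iy_i)\to0$, we have $\dist(q_i,\gamma_iq_i)<5\eta$ for large $i$. Both points lie on $\pi_i^{-1}(\Sigma_i)$. By Theorem~\ref{thm:level}~(i) in $N_i$, they are joined by a path $\sigma$ in $\pi_i^{-1}(\Sigma_i)\cap B_{5L\eta}(q_i)$. The projection of $\sigma$ is a loop in $\Sigma_i\cap B_{5L\eta}(\bar q_i)$. By Theorem~\ref{thm:level}~(ii) in $\overline N_i$, this loop is contractible. So $\sigma$ is closed, that is, $\gamma_iq_i=q_i$. This is a contradiction.

\medskip

\emph{Step 2: The case $k=n-3$.} Passing to a tangent cone at $(0,w)$, we may assume that $W=C(Z)$ and that $w$ is the vertex. The cross-section $Z$ is an $\RCD(1,2)$ space \cite{Ketterer}, so it is connected. The isometry $\gamma$ is induced by an isometry of $Z$.

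Suppose that $\gamma$ fixes a point of $Z$. Then it fixes the corresponding ray and preserves the radial coordinate of $C(Z)$. A tangent cone at an interior point of this ray is an $(n-2)$-split fixed point, contrary to Step 1.

Hence $\gamma$ acts on $Z$ without fixed points, and $Z\to Z/\langle\gamma\rangle$ is a connected covering of degree $p$. But $\R^{n-3}\times C(Z/\langle\gamma\rangle)$ is the noncollapsed limit of the manifolds $\overline N_i$. By Theorem~\ref{thm:sphere}, $Z/\langle\gamma\rangle$ is a sphere, which has no such covering. \qed

\section{Proof of the codimension four results}

\subsection{Proof of Theorem~\ref{thm:eps}}

Suppose that the statement fails for $(M_i,x_i)$, radii $r_i\le1$, and $\eps_i\to0$. Multiply distances by $(\sqrt{\eps_i}\,r_i)^{-1}$. Then
\[
\Ric\ge-(n-1)\eps_i\,,\qquad\vol(B_1(x_i))\ge c(n,v)>0\,,\qquad\sys(x_i)\le\sqrt{\eps_i}\,.
\]
After passing to a subsequence, $(M_i,x_i)$ converges to a space $X=\R^{n-3}\times X'$.

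Let $(N_i,y_i)$ be the universal cover. Let $\gamma_i\ne1$ be a deck transformation that moves $y_i$ by at most $\sqrt{\eps_i}$. Suppose that $1,\gamma_i,\dots,\gamma_i^m$ are distinct. Translating a fundamental domain, as in \cite{AndersonShort}, we find
\[
(m+1)\vol(B_1(x_i))\le\vol\big(B_{1+m\sqrt{\eps_i}}(y_i)\big)\,.
\]
For fixed $m$, the right-hand side is at most $\omega_n+o(1)$. So the orders of the $\gamma_i$ are bounded. Taking powers and a subsequence, we may assume that all $\gamma_i$ have the same prime order $p$, and that $\dist(y_i,\gamma_iy_i)\to0$.

Along a further subsequence, $(N_i,y_i)$ converges equivariantly with its deck group to $(Y,y,H)$, where $Y/H=X$ \cite{FY}. Moreover, $\gamma_i$ converges to an element $\gamma\in H$ fixing $y$.

Let $t:Y\to X\to\R^{n-3}$ be the composition of the two projections. Lines in $X$ lift to lines in $Y$. So, for each unit vector $a\in\R^{n-3}$, the $1$-Lipschitz function $a\cdot t$ grows with unit speed along a line through $y$. By the splitting theorem \cite{CC96}, it is the coordinate of the corresponding Euclidean factor. It follows that $Y=\R^{n-3}\times W$, with $t$ as the first projection.

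The map $t$ is $H$-invariant, so $\gamma$ acts trivially on $\R^{n-3}$. We have produced an $(n-3)$-split fixed point, which contradicts Proposition~\ref{prop:fixed}. \qed

\subsection{Proof of Corollary~\ref{cor:sys}}

We use the estimates of Cheeger, Jiang and Naber \cite[Theorems 1.7 and 1.9]{CJN}. For manifolds satisfying \eqref{eq:class} and for their limits, they state that
\begin{equation}\label{eq:CJN}
\haus^n\big(B_1(p)\cap B_s(\Sing^{n-4}_{\eps,s})\big)+\haus^n\big(B_1(p)\cap B_s(\Sing^{n-4}_{\eps})\big)\le C(n,v,\eps)\,s^4\,.
\end{equation}

For (i), note that all unit balls centred in $B_1(p)$ have volume at least $c(n)v$. Take $\eps$ from Theorem~\ref{thm:eps} for this bound. We may assume that $r<\eps$. If $x\in B_1(p)$ and $\sys(x)\le r$, then $x\in\Sing^{n-4}_{\eps,r/\eps}$. So (i) follows from \eqref{eq:CJN}.

For (ii), fix $x\in M$. There are radii $r_j\to\infty$ such that $B_{r_j}(x)$ is $(n-3,o(1))$-symmetric. Theorem~\ref{thm:eps}, applied after rescaling, gives $\sys(x)>\eps r_j$ for all large $j$. Hence $\sys(x)=\infty$. \qed

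\subsection{Proof of Theorem~\ref{thm:covers}}

All unit balls in $M_i$ have volume at least $v'=v'(n,v,D)$. Let $\eps=\eps(n,v')$ be as in Theorem~\ref{thm:eps}, and set
\[
S:=\Sing^{n-4}_\eps(X)\,.
\]
The volume estimate follows from \eqref{eq:CJN}. In particular, $S$ is thin.

If $x\notin S$, then some ball $B_r(x)$ is $(n-3,\eps)$-symmetric. This is an open condition. Thus Theorem~\ref{thm:eps} gives
\begin{equation}\label{eq:sysbound}
\liminf_{i\to\infty}\sys(x_i)>0\qquad\text{whenever }M_i\ni x_i\to x\notin S\,.
\end{equation}

(i) Fix such points $x_i$, and use their lifts as base points for the actions of $\Gamma_i:=\pi_1(M_i)$ on the universal covers. By \eqref{eq:sysbound} and Bishop--Gromov, $\#\Gamma_i(4D)$ is bounded. Along a subsequence, the sets $\Gamma_i(4D)$ have the same partial multiplication table. By Lemma~\ref{lem:presentation}, we can identify all $\Gamma_i$ with one group $\Gamma$, in such a way that $\Gamma_i(4D)$ is a fixed finite generating set.

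An element of word length $m$ moves the base point by at most $4Dm$. Conversely, an element that moves it by at most $s$ has word length at most $s/D+1$, as one sees by subdividing a geodesic. Along a further subsequence, the universal covers and the actions therefore converge to a proper isometric action of $\Gamma$ on a noncollapsed Ricci limit space $Y$. The quotient is $X$. Let $\pi:Y\to X$ be the projection.

(ii) By \eqref{eq:sysbound}, the action is free on $Y\setminus\pi^{-1}(S)$.

Bounded subsets of $X$ lying in $S$ can be covered by $O(r^{4-n})$ balls of radius $r$. By properness, the same holds for bounded subsets of $\pi^{-1}(S)$. So Lemma~\ref{lem:convex} shows that $\pi^{-1}(S)$ does not disconnect any connected open subset of $Y$.

Let $y\in Y$ lie over $x$, and let $\Gamma_y$ be its stabilizer. For all small $r$, the map
\[
B_r(y)\setminus\pi^{-1}(S)\to B_r(x)\setminus S
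\]
is a connected regular covering with deck group $\Gamma_y$. We obtain surjections $\pi_1(B_r(x)\setminus S)\to\Gamma_y$ that are compatible with inclusions. Hence the stable image $I_R\cong\pi_1^{\loc}(X\setminus S,x)$, from the proof of Theorem~\ref{thm:thin}, maps onto $\Gamma_y$.

(iii) Likewise, $Y\setminus\pi^{-1}(S)\to X\setminus S$ is a connected regular covering with deck group $\Gamma$. So $\Gamma$ is a quotient of $\pi_1(X\setminus S)$. As every subsequence has a further subsequence of this kind, (iii) holds for all large $i$. \qed

\subsection{Proof of Corollary~\ref{cor:stable}}

We first show that the actions in Theorem~\ref{thm:covers} are free. A point with a tangent cone splitting off $\R^{n-3}$ does not lie in $S$. So every $x\in S$ has a bi-Lipschitz chart.

In this chart, $S$ becomes a relatively closed set of Minkowski dimension at most $n-4$. The complement of such a set in a small Euclidean ball is simply connected. Indeed, every loop in the complement is homotopic there to a polygon. The points whose cone over the polygon meets the set have Hausdorff dimension at most $n-2$, so we can contract the polygon to any other point of the ball. Thus $\pi_1^{\loc}(X\setminus S,x)$ is trivial, and Theorem~\ref{thm:covers}~(ii) gives freeness.

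It follows that $\sys$ has a positive lower bound on $M_i$ that is independent of $i$. Otherwise, along a subsequence, some nontrivial elements would have displacement tending to zero at points within distance $D$ of the base point. These elements have bounded word length, so one of them would have a fixed point in $Y$.

All sufficiently short loops in $X$ are contractible as well, by \cite{PanWei} and compactness. For large $i$, transferring fine polygonal loops between $M_i$ and $X$ therefore defines homomorphisms of fundamental groups in both directions. They are inverse to each other; see \cite[Section 2]{SW}. \qed

\end{document}
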